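\documentclass[12pt]{article}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Deformation spaces of hyperbolic orbifolds with arbitrary local topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every compact effectively closed subset of Euclidean space occurs, up to a Euclidean factor, as an open subset of the deformation space of a finitely generated Kleinian group in dimension $9$. Conversely, every such deformation space is locally effectively closed. If one trace is prescribed, every finite dimensional compact metric space occurs. For discrete subgroups of $GL_N(\R)$ the Euclidean factor can be removed.
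\end{abstract}

\section{Introduction}

Bromberg discovered that a deformation space of Kleinian groups can fail to be locally connected \cite{B}, and Magid found the same failure for an infinite family of pared manifolds \cite{M1} and for closed surface groups \cite{M2}. These results raise the question of how complicated the local topology of a deformation space can be. We answer this question, up to a Euclidean factor, when the dimension is allowed to exceed three. The only restriction comes from computability theory.

For a finitely generated group $\Gamma$, let $AH_n(\Gamma)$ be the space of conjugacy classes of discrete faithful representations of $\Gamma$ into ${\rm Isom}(\Hy^n)=O^+(n,1)$, with the algebraic topology. Its points are marked hyperbolic $n$-orbifolds. To exclude elementary behavior, we consider groups with \emph{trivial radical}, meaning that they have no nontrivial solvable normal subgroup.

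In dimension three, components of the interior of a deformation space can bump \cite{AC} and self-bump \cite{McM}, although the space is locally connected at many boundary points \cite{BBCM} and is always the closure of its interior \cite{NS, O}. Much less is known in higher dimensions (see \cite{Ksurvey}), where Kapovich and Potyagailo used fibered 3-manifolds to show that finitely generated Kleinian groups lose their finiteness properties \cite{KP}. If discreteness is ignored, there is a universality theorem. Building on work of Mn\"ev \cite{Mnev}, Kapovich and Millson showed that representation varieties have arbitrary algebraic singularities, up to a smooth factor \cite{KM}. Algebraic sets are locally contractible, however, so this does not reach the kind of pathology that Bromberg found.

A closed set $K\subset\R^d$ is \emph{effectively closed} if some algorithm lists a family of rational open balls whose union is $\R^d-K$. Examples include the Cantor set, the Hawaiian earring, the Menger curve, the dyadic solenoid, the Mandelbrot set and the standard models of the pseudo-arc. Our main result is the following.

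\begin{thm}\label{main}
If $K\subset\R^d$ is non-empty, compact and effectively closed, then there is a finitely generated group $\Gamma$ with trivial radical such that $AH_9(\Gamma)$ has an open subset homeomorphic to $K\times\R^k$ for some $k$.

Conversely, for every $n$ and every finitely generated group $\Gamma$ with trivial radical, each point of $AH_n(\Gamma)$ has a neighborhood homeomorphic to a compact effectively closed set.
\end{thm}

The computability restriction disappears for relative deformation spaces, in which the trace of a single element is prescribed.

\begin{cor}\label{relative}
For each $d$ there are a finitely generated group $\Gamma$, an element $\gamma\in\Gamma$, an open set $U\subset AH_9(\Gamma)$ and an integer $k$ with the following property. For every non-empty compact $K\subset\R^d$, some level set $\{\rho\in U:\tr\rho(\gamma)=t\}$ is homeomorphic to $K\times\R^k$.
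\end{cor}

The paper is organized as follows. Section \ref{background} contains background and the converse part of Theorem \ref{main}. In Section \ref{fibered} we build a doubly degenerate surface group whose monodromy has a prescribed action on homology and whose closest pairs of horoballs are known. In Section \ref{detecting} we place this group in $\Hy^3\subset\Hy^9$, let it rotate the normal directions by a homomorphism to a $3$-torus, and attach reflections at its cusps. The resulting group is discrete and faithful exactly when the orbit of that homomorphism under the monodromy avoids certain balls and touches certain spheres. In Section \ref{construction} we choose these conditions so that the orbit must run a Turing machine, whose output excludes the parameters outside $K$.

With projective reflections and a different source of computation, we can dispense with the Euclidean factor. Let $AH(\Gamma,G)$ denote the space of characters of discrete faithful representations of $\Gamma$ into a matrix group $G$. In Section \ref{projective} we prove the following.

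\begin{thm}\label{second}
A non-empty compact space is homeomorphic to an open subset of $AH(\Gamma,GL_N(\R))$, for some $N$ and some finitely generated $\Gamma$ with trivial radical, if and only if it is homeomorphic to an effectively closed subset of some $\R^d$.
\end{thm}

A compact open subset is a union of components, so we obtain the following examples.

\begin{cor}
The pseudo-arc, the dyadic solenoid, the Menger curve and the Mandelbrot set are each homeomorphic to a connected component of some $AH(\Gamma,GL_N(\R))$.
\end{cor}

\section{Background and Definitions}\label{background}

\subsection{Deformation Spaces}

Let $G$ be $O^+(n,1)$ or $GL_N(\R)$, and let $\Gamma$ be finitely generated with trivial radical. We give $AH(\Gamma,G)$ the topology of pointwise convergence. Finitely many traces embed it in some $\R^M$. Non-elementary representations into $O^+(n,1)$ are conjugate if and only if they have the same character, and they converge up to conjugacy if and only if their characters do. Thus $AH(\Gamma,O^+(n,1))=AH_n(\Gamma)$.

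The next lemma proves the converse parts of Theorems \ref{main} and \ref{second}, since a compact open subset of $AH(\Gamma,G)$ is a finite union of the sets it describes. It is an effective version of the usual proof that discrete faithful representations form a closed set \cite{GM}.

\begin{lem}
The intersection of $AH(\Gamma,G)$ with a closed rational ball in $\R^M$ is compact and effectively closed.
\end{lem}

\begin{proof}
We may assume that $\Gamma$ is linear, so its word problem is solvable \cite{Rabin}. By theorems of Zassenhaus, solvable subgroups of $G$ have derived length at most some $l$, and there is a rational $\epsilon>0$ such that the elements of a discrete subgroup within $\epsilon$ of the identity generate a nilpotent group \cite[Theorem 8.16]{Rag}. So every discrete faithful $\rho$ satisfies
\[
(*)\qquad \langle\gamma\in\Gamma:\|\rho(\gamma)-1\|<\epsilon\rangle\ \text{ is solvable of derived length at most } l.
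\]
Conversely, the subgroup in $(*)$ contains the preimage of the identity component of $\overline{\rho(\Gamma)}$. This preimage is normal, so $(*)$ makes it trivial, and $\rho$ is discrete and faithful.

A failure of $(*)$ is witnessed by finitely many strict rational polynomial inequalities and one nontrivial word. Also, $\Hom(\Gamma,G)$ is cut out by finitely many relations. Hence the discrete faithful representations whose generators and their inverses have norm at most an integer $R$ form a compact effectively closed set. By the properness theorem for minimal vectors \cite{RS}, when $R$ is large every point of $AH(\Gamma,G)$ in the given ball is the character of such a representation. Finally, rational polynomial maps preserve the class of compact effectively closed sets.
\end{proof}

\subsection{Reflection Groups}

A reflection of a real vector space $V$ is a map $r(x)=x-\alpha(x)v$ with $\alpha(v)=2$. For two distinct reflections, put $a=\alpha_1(v_2)$ and $b=\alpha_2(v_1)$. We use the following elementary facts.
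\begin{itemize}
\item If $r_1$ and $r_2$ commute, then $a=b=0$.
\item If $r_1r_2$ has finite order $m$, then $ab=4\cos^2(\pi j/m)$ with $j$ prime to $m$.
\item If $0<ab<4$, then $\langle r_1r_2\rangle$ is finite or is not discrete.
\end{itemize}

\begin{lem}\label{vinberg}
Let a group $H$ act discretely and faithfully on $V$, permuting a family of pairs $(\alpha_i,v_i)_{i\in I}$ with $\alpha_i(v_i)=2$. Suppose that the set $C=\{x:\alpha_i(x)>0\text{ for all }i\}$ has non-empty interior. Suppose also that for $i\neq j$ the numbers $\alpha_i(v_j)$ and $\alpha_j(v_i)$ are both zero or both negative, and that their product either equals $4\cos^2(\pi/m_{ij})$ for an integer $m_{ij}\geq2$, or is at least $4$, in which case we set $m_{ij}=\infty$. Let $W$ be the Coxeter group with labels $m_{ij}$.

Then $W\rtimes H$ acts discretely and faithfully on $V$. It has trivial radical if each $h\neq1$ moves infinitely many indices and each $i$ has $m_{ij}=\infty$ for infinitely many $j$.
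\end{lem}

\begin{proof}
For $w\neq1$ in $W$, Vinberg's theorem \cite{V}, applied to the finitely many generators occurring in $w$, gives $wC\cap C=\emptyset$. Since $H$ preserves $C$, an element $wh$ acting close enough to the identity has $w=1$, and then $h=1$.

If the radical is nontrivial, there is a nontrivial abelian normal subgroup. It meets $W$ nontrivially, because an element $wh$ with $h\neq1$ does not commute with $r_i$ when $hi\neq i$ and $r_{hi}$ does not occur in $w$. So it contains some $w\neq1$ in $W$, with support $J\subset I$. Choose $i\in J$ and $j\notin J$ with $m_{ij}=\infty$. The group $W_{J\cup\{j\}}$ is an amalgam over $W_{J-\{i\}}$, and normal forms show that $w$ does not commute with $r_jwr_j$. This is a contradiction.
\end{proof}

\section{The Fibered Manifold}\label{fibered}

For a pseudo-Anosov map $f$ of a punctured surface $S$, let $N_f\cong S\times\R$ be the infinite cyclic cover of its hyperbolic mapping torus. Once cusp neighborhoods are chosen, the \emph{length} of a geodesic running between cusps means the signed distance between the horoballs at the ends of a lift.

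\begin{lem}\label{manifold}
There is a universal $\delta>0$ with the following property. Let $r\geq2$, $A\in GL_r(\Z)$ and $\chi_1,\dots,\chi_J\in\Z^r$. Then there are a closed surface $\overline S$ with $H_1(\overline S)=\Z^r\oplus\Z^r$, a surface $S\subset\overline S$ with punctures $p_j,p_j',o_j,o_j'$ $(1\leq j\leq J)$, a pseudo-Anosov map $f$ of $S$ fixing each puncture, and simple arcs $a_j$ from $p_j$ to $p_j'$ such that:
\begin{enumerate}
\item The cycle $f^n(a_j)-a_j$ has class $((A^n-1)\chi_j,0)$ for all $n\in\Z$.
\item The cusps $p_j,p_j'$ of $N_f$ have neighborhoods for which all the geodesics $f^n(a_j)$ have length $0$, and every other geodesic between these cusps has length at least $\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Take disjoint disks $D_j$ in a closed surface $\overline S$ of genus $r$, and remove four points from each. We drop the index $j$ for now and regard the punctured disk $D$ as a sphere with holes $o,p,p',o',\infty$ in cyclic order. Let $\alpha,\beta,\alpha',\gamma,\gamma'$ surround the consecutive pairs $(o,p)$, $(p,p')$, $(p',o')$, $(o',\infty)$, $(\infty,o)$. Let $a$ be the arc from $p$ to $p'$ inside $\beta$.

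Let $S_1$ be obtained from $\overline S$ by collapsing the disks inside all the curves $\alpha_j,\alpha_j'$ to punctures. Some mapping class of $S_1$ fixes the punctures, acts on $H_1(\overline S)$ by $A\oplus(A^T)^{-1}$, and adds $((A-1)\chi_j,0)$ to each $a_j$. The last condition is arranged by point pushing. Composing with a high power of a suitable pseudo-Anosov product of twists about separating curves, we obtain a pseudo-Anosov map $f_1$ with the same properties. Remove the curves $\partial D_j$ from one fiber of its mapping torus. The result is atoroidal, hence hyperbolic, and the pairs of pants $P_j=D_j\cap S_1$ in it can be taken disjoint and totally geodesic \cite{Adams}.

We now use a construction of Agol \cite[Section 2]{Agol}. Consider the loop of pants decompositions of $D$ given by
\[
\{\alpha,\alpha'\},\ \{\alpha,\gamma\},\ \{\beta,\gamma\},\ \{\beta,\gamma'\},\ \{\alpha',\gamma'\},\ \{\alpha,\alpha'\}.
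\]
Each move determines a block, which is the double of a regular ideal octahedron along four alternate faces. Its boundary consists of the two pairs of pants removed by the move and the two created by it. Glue the five blocks along matching pants, cyclically, except for the two copies of the pants bounded by $\alpha,\alpha',\infty$. This gives a fixed hyperbolic manifold $M_0$ with two totally geodesic boundary components.

Use in each octahedron the horoballs that touch at the midpoints of the edges. Each of them misses the faces not containing its center. Each edge is a seam of one of the pants. No pair of pants contains $p$ twice or $p'$ twice, only the one inside $\beta$ contains both, and the boundary of $M_0$ contains neither. So the closed cusp neighborhoods of $p$ and $p'$ lie at positive distance from $\partial M_0$, and they are embedded and disjoint except for one tangency along $a$.

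Cut the drilled mapping torus along each $P_j$ and insert a copy of $M_0$. In the resulting manifold, all geodesics between the cusps $p_j,p_j'$ other than the $a_j$ have length at least some $\delta_0>0$ depending only on $M_0$. Topologically, this manifold is the complement of level copies of $\partial D_j,\alpha_j,\beta_j,\alpha_j',\gamma_j,\gamma_j'$ in the mapping torus of an extension of $f_1$ to $S$. Performing $1/q$ Dehn filling on these curves composes the monodromy with twists about curves in the disks $D_j$. The new monodromy $f$ therefore satisfies (1).

As $q\to\infty$, the filled manifolds are hyperbolic and converge geometrically to the unfilled one \cite{T}. For large $q$, then, $f$ is pseudo-Anosov, and a small adjustment of the cusp neighborhoods gives (2) with $\delta=\delta_0/2$.
\end{proof}

\section{Detecting Discreteness}\label{detecting}

Let $T=(\R/2\pi\Z)^3$ act on $\C^3$ by rotating the coordinates, and let
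\[
\Phi=\{(0,0,0),(0,\pi,\pi),(\pi,0,\pi),(\pi,\pi,0)\}\subset T.
\]
Write $\T=T/\Phi=\R^3/\Lambda$. We fix a basis $e_1,e_2,e_3$ of $\Lambda$, and let $|z|$ denote the distance from $z\in\T$ to $0$ in the supremum norm for this basis. For the unit vector $\nu=(1/\sqrt2,1/2,1/2)\in\C^3$, put
\[
G(\theta)=\langle\nu,\theta\cdot\nu\rangle=\tfrac12\cos\theta_1+\tfrac14\cos\theta_2+\tfrac14\cos\theta_3,
\qquad Q(\theta)=1-\max_{\varepsilon\in\Phi}G(\theta+\varepsilon).
\]
The function $Q$ is defined on $\T$, is non-negative, and vanishes only at $0$. Fix $0<s_0<1/100$ so small that $(1-s_0)^2e^\delta>1$ and the set $B=\{Q\leq s_0\}$ has the following properties. It lies in $\{|z|<1/100\}$, it is convex, and $Q$ has positive definite Hessian on it. On its lift through $0$ we have $G(\theta+\varepsilon)<1/2$ for $\varepsilon\neq0$.

Let $A\in GL_r(\Z)$ with $r\geq 2$, and consider an unknown $\varphi\in\Hom(\Z^r,\T)$. A \emph{signal} is a sequence $z_n=\varphi(A^n\chi)$ with $\chi\in\Z^r$. A \emph{detector} consists of a signal $z$, a finite set $E\subset\Z$, a constant $\kappa=1-\cos(\pi/m)$ with $m\geq3$ an integer, and two unknowns of its own, $w\in\T$ and $s\in(0,s_0)$. It is \emph{satisfied} if
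\begin{equation}\label{detector}
Q(w+z_n)\geq s\quad(n\notin E),\qquad Q(w+z_n)=s-\kappa\quad(n\in E).
\end{equation}
A \emph{system} consists of $A$ and finitely many detectors. A \emph{window} is an open set of values of all the unknowns, homeomorphic to a ball, on which $w+z_n\in B$ for every detector and every $n\in E$.

\begin{prop}\label{realize}
Let $X\neq\emptyset$ be the set of solutions of a system in a window. There is a finitely generated group $\Gamma$ with trivial radical such that $AH_9(\Gamma)$ has an open subset homeomorphic to $X\times\R^k$ for some $k$.
\end{prop}

\begin{proof}
We first add one condition of the form \eqref{detector} with $\chi=0$, $E=\Z$, $m$ large and $w$ near $0$. This only multiplies $X$ by a ball. Apply Lemma \ref{manifold} to $A$ and the vectors $\chi_j$ of all the conditions. Let $H=\pi_1(S)$ and let $\sigma:H\to SO^+(3,1)$ be the holonomy of $N_f$.

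A future-pointing null vector $\ell\in\R^{3,1}$ determines the horoball $\{x:-\langle x,\ell\rangle<1\}$, and horoballs at signed distance $d$ have $-\langle\ell,\ell'\rangle=2e^d$. For each puncture $p$, choose a peripheral element $c_p\in H$ and a null vector $\ell_p$ fixed by it. We take $\ell_{p_j}$ and $\ell_{p_j'}$ to represent the horoballs of Lemma \ref{manifold} at the ends of a lift of $a_j$.

\smallskip\noindent\emph{The representations.}
Write $\R^{9,1}=\R^{3,1}\oplus\C^3$. Our parameters are a homomorphism $\tilde\varphi:H_1(\overline S)\to T$ and, for each puncture $p$, a phase $\omega_p\in T$ and a scale $u_p>0$. We normalize $\omega_{o_1}=0$. Let $(h,\varepsilon)\in H\times\Phi$ act by $\sigma(h)\oplus(\tilde\varphi(h)+\varepsilon)$. Let $r_p$ be the reflection in the unit vector
\[
v_p=(u_p\ell_p,\ \omega_p\cdot\nu).
\]
Let $I$ be the union of the orbits of the $v_p$. Since $v_p$ has stabilizer $\langle c_p\rangle$, the $(H\times\Phi)$-set $I$ does not depend on the parameters.

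The parameters determine values of the unknowns. Namely, $\varphi$ is the restriction of $\tilde\varphi$ to the first $\Z^r$, taken modulo $\Phi$, and
\[
w_j=\omega_{p_j'}-\omega_{p_j}-\varphi(\chi_j),\qquad s_j=2-2u_{p_j}u_{p_j'}.
\]
Since the window $\mathcal O$ is a ball, there is an open set of parameters $\tilde{\mathcal O}\cong\mathcal O\times\R^k$ on which this map is the projection to $\mathcal O$. We choose it so that $u_{p_j},u_{p_j'}>1-s_0$, the scales $u_{o_j},u_{o_j'}$ are large, and $\omega_{o_1'}$ is near $(\pi/2,\pi/2,\pi/2)$.

On $\tilde{\mathcal O}$, the inner products of distinct vectors in $I$ are as follows.
\begin{enumerate}
\item[(a)] For vectors with the same null part, they are $G(\varepsilon)\in\{0,-1/2\}$.
\item[(b)] For vectors whose null parts lie at the ends of a lift of $f^n(a_j)$, they are the four numbers $s_j-2+G(\theta)$, where $\theta\in T$ lifts $w_j+\varphi(A^n\chi_j)$. The largest is $s_j-1-Q(w_j+\varphi(A^n\chi_j))$.
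\item[(c)] For all other pairs, the null parts have inner product less than $-2$, so the inner product is less than $-1$.
\end{enumerate}

Let $\tilde X\cong X\times\R^k$ be the set of parameters in $\tilde{\mathcal O}$ lying over $X$. On $\tilde X$, the numbers in (b) are at most $-1$, except that for $n\in E$ exactly one of the four equals $-\cos(\pi/m)$. Which one it is does not depend on the parameter, because $\tilde{\mathcal O}$ is connected and $\mathcal O$ is a window. So the Coxeter labels are constant on $\tilde X$. Let $W$ be the Coxeter group they define, and put $\Gamma=W\rtimes(H\times\Phi)$. This group is generated by $H$, $\Phi$ and the $r_p$.

For $x_0\in\Hy^3$, the numbers $-\langle x_0,v\rangle$ with $v\in I$ have a positive lower bound, and the $\C^3$ parts of the vectors $v$ have length one. Hence $\langle x,v\rangle<0$ for all $v\in I$ and all $x$ near $x_0$. Lemma \ref{vinberg}, applied to the pairs $(-2\langle\cdot,v\rangle,-v)$, shows that $\Gamma$ has trivial radical and that each $\xi\in\tilde X$ gives a discrete faithful representation $\rho_\xi$.

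The map $\xi\mapsto[\rho_\xi]$ is continuous. To see that it is injective, note that an isometry conjugating $\rho_\xi$ to $\rho_{\xi'}$ commutes with $\Phi$. It therefore preserves $\R^{3,1}$ and each of the three copies of $\C$. It is the identity on $\R^{3,1}$ because it centralizes $\sigma(H)$. It fixes $\nu$ because $\omega_{o_1}=0$, so on each $\C$ it is the identity or complex conjugation. The condition on $\omega_{o_1'}$ excludes conjugation.

\smallskip\noindent\emph{Openness.}
It remains to show that a discrete faithful $\rho$ near $\rho_\xi$ is conjugate to $\rho_{\xi'}$ for some $\xi'\in\tilde X$ near $\xi$.

After a small conjugation, $\rho$ agrees with $\rho_\xi$ on the finite group $\Phi$. Since $H$ commutes with $\Phi$, we have $\rho|_H=\sigma'\oplus\varphi'$ with $\sigma':H\to SO^+(3,1)$ and $\varphi':H\to T$. As $T$ is compact and $H$ is torsion free, $\sigma'$ is discrete and faithful.

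Each $\rho(r_p)$ is the reflection in a unit vector $v_p'$ near $v_p$. The Coxeter relations from (a), together with continuity, give $\langle v_p',\varepsilon v_p'\rangle=G(\varepsilon)$ for all $\varepsilon\in\Phi$. These four linear equations determine the squared norms of the four components of $v_p'$. Thus $v_p'=(\ell_p',\omega_p'\cdot\nu)$ with $\ell_p'$ null. Since $c_p$ commutes with $r_p$, it fixes $v_p'$. Therefore $\varphi'(c_p)=0$ and $\sigma'(c_p)$ is parabolic.

Now let $a$, from $p$ to $p'$, be the arc belonging to the added condition with $E=\Z$. For each $n$, choose $h_n\in H$ such that a lift of $f^n(a)$ joins the fixed points of $c_p$ and $h_nc_{p'}h_n^{-1}$. Some reflection at one end and some reflection at the other have a product of finite order in $\Gamma$. It follows that $-\langle\ell_p',\sigma'(h_n)\ell_{p'}'\rangle\leq2$. The trace of a product of two parabolics is bounded in terms of the distance between their normalized horoballs. So, if $\beta$ is the simple closed curve surrounding $a$, the curves $f^n(\beta)$ have bounded $\sigma'$-length for $n\in\Z$.

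These curves converge projectively to the two invariant laminations of $f$ as $n\to\pm\infty$. By continuity of length \cite{Brock}, neither lamination is realized by $\sigma'$. They are minimal and filling, so they are its two ending laminations. The Ending Lamination Theorem \cite{BCM} says that a doubly degenerate surface group is determined up to isometry by these laminations. Thus $\sigma'$ is conjugate to $\sigma$, necessarily by an isometry near the identity.

After this conjugation, $\rho$ is given by parameters $\xi'\in\tilde{\mathcal O}$ near $\xi$. The equations in \eqref{detector} are finite in number, since those of the added condition all coincide. They hold at $\xi'$ by the Coxeter relations and continuity. If one of the inequalities failed, then by (b) some inner product would lie in $(-1,0)$ for a pair with label $\infty$. This is impossible for a discrete faithful representation. Hence $\xi'\in\tilde X$.
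\end{proof}

\section{Constructing Groups whose Deformation Spaces Have Prescribed Topology}\label{construction}

We can now prove the remaining part of the main theorem.

\medskip\noindent
\textbf{Theorem \ref{main}.} \textit{If $K\subset\R^d$ is non-empty, compact and effectively closed, then there is a finitely generated group $\Gamma$ with trivial radical such that $AH_9(\Gamma)$ has an open subset homeomorphic to $K\times\R^k$.}
\medskip

By Proposition \ref{realize}, it suffices to find a system whose solution set in some window is $K$ times a ball.

We describe $A$ and $\varphi$ by means of sequences. Let $P$ be an integer polynomial with leading and constant coefficients $\pm1$. A sequence $\Z\to\T$ satisfying the linear recurrence given by $P$ is the same as a homomorphism $\Z[t,t^{-1}]/(P)\to\T$. So any finite list of such unknown sequences can serve as $\varphi$, with $A$ the shift, and every integer combination of their shifts is a signal. We use \emph{periodic} unknowns, with $X_{n+3}=X_n$, and \emph{hyperbolic} unknowns, with $Y_{n+3}+Y_{n-3}=bY_n$ for $b=100$ or $b=100^2-2$.

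The first lemma lets us impose open conditions on a signal.

\begin{lem}\label{robust}
Let $z$ be a signal and let $z^*$ be a sequence with $|z_n^*|\leq1/6$ for all $n$. Let $R$ be a residue class modulo $3$, and let $O\subset\T$ be an open set containing the closure of $\{z_n^*:n\in R\}$. We can add finitely many periodic unknowns and detectors, and confine the new unknowns to an open ball, so that everywhere on this ball the new detectors are satisfied if $z=z^*$, and are satisfied only if $z_n\in O$ for all $n\in R$.
\end{lem}

\begin{proof}
For each $\zeta\notin O$, choose $0<\eta<s_0/3$ with $Q(z_n^*-\zeta)>3\eta$ for $n\in R$. Finitely many of the sets $\{Q(\cdot-\zeta)<\eta\}$ cover $\T-O$. For each of them add a periodic unknown $X$ and a detector with signal $z+X$ and $E=\emptyset$. Keep $X_n$ near $-\zeta$ for $n\in R$ and near $(e_1+e_2+e_3)/2$ otherwise. Keep $(w,s)$ near $(0,2\eta)$.
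\end{proof}

Next we write points of $\T$ in digits. Let $0<\mu<1$ satisfy $\mu+\mu^{-1}=100$. For a bounded sequence $a$ in $\Lambda$, put
\[
[a]_i=\frac1{100-2\mu}\sum_{l\in\Z}\mu^{|l|}a_{i+l}.
\]
This is the unique bounded solution in $\R^3$ of $100y_i-y_{i+1}-y_{i-1}=a_i$. Its image in $\T$, also written $[a]$, satisfies $y_{i+1}+y_{i-1}=100y_i$.

A \emph{digit} is an element of $\Lambda$ whose coordinates in the basis $e_1,e_2,e_3$ lie in $[-100,100]$. It is \emph{remote} if all its coordinates have absolute value in $[20,80]$. The remote digit $50(e_1+e_2+e_3)$ is the \emph{blank}. A word of odd length is \emph{quiet} if all its digits, except possibly the central one, are remote.

\begin{lem}\label{digits}
If $a$ is a sequence of digits and $a_i$ is remote, then $|[a]_i|>1/6$. For every non-empty open $O\subset\T$, there is a quiet word such that $[a]_i\in O$ whenever that word occurs, centered at $i$, in a sequence of digits $a$.
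\end{lem}

\begin{proof}
All coordinates of $[a]$ are at most $100/98$ in absolute value. So each coordinate of $[a]_i-a_i/100$ is at most $2/98$ in absolute value, which gives the first claim.

For the second, work in one coordinate. Given $\zeta\in[0,1)$, expand
\[
(100-2\mu)\zeta=a_0+\sum_{l\geq1}t_l\mu^l
\]
with integers $a_0,t_l\in[0,99]$. Write $t_l=a_l+a_{-l}$, taking $a_{-l}=-20$ if $t_l\leq60$ and $a_{-l}=40$ otherwise. Then $|a_{\pm l}|\in[20,80]$. A long central subword determines the central value to any required accuracy.
\end{proof}

The following lemma supplies the computation. It adapts Robinson's idea of running a Turing machine on rows that double in length \cite{Rob}.

\begin{lem}\label{machine}
Let $u_1,u_2,\dots$ be a computable sequence of non-empty words of digits. There are a finite set $\Sigma$, a map $\pi$ from $\Sigma$ to the digits, a set $\mathcal R\subset\Sigma^4$ and a sequence $x\in\Sigma^\Z$ such that:
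\begin{enumerate}
\item The sequence $\pi(x)$ consists of $u_1,u_2,\dots$, in order, with blanks elsewhere.
\item The sequence $x$ is the only one that has the given values $x_0,\dots,x_3$ and satisfies $(x_i,x_{i+1},x_{2i},x_{2i+1})\in\mathcal R$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Positions $i\leq0$ carry a symbol $*$. This is forced by $x_0=*\neq x_1$ and the rule that $x_{i+1}=*$ implies $x_i=*$. Call $[2^t,2^{t+1})$ row $t$. We mark the first position of each row, using the rules that $1$ is marked, that $2i$ is marked exactly when $i$ is, and that $2i+1$ is unmarked for $i\geq1$.

Consider a deterministic finite automaton that scans rows $t$ and $t+1$ together, reading positions $i,2i,2i+1$ in one step. We can record its states along row $t$, start it at the marked position, and require acceptance at the end of the row. In this way $\mathcal R$ can impose any relation between consecutive rows that such an automaton recognizes, and the recorded states are uniquely determined.

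Each row $t\geq1$ will hold a configuration of a deterministic Turing machine with finitely many tape cells. The cells are written in order, with spaces between and after them. Row $1$ has one cell and one space. In passing to the next row, the cell at position $i$ moves to position $2i$, and the machine performs one step. If the last cell was at position $j$, an empty cell is appended at $2j+1$. The exception is a special request state, in which a non-empty block of consecutive cells, containing arbitrary digits and labeled as new, is appended starting at $2j+1$. The label is removed in the following row. All other positions are spaces, and a halting configuration has no successor. A finite automaton can check all of this. Let $\pi$ read the digits in new cells and return the blank elsewhere.

For $l=1,2,\dots$, the machine computes $u_l$, waits for as many steps as $u_l$ has digits, and makes a request. It then compares the new block with $u_l$ and halts if they differ. The number of spaces after the last cell doubles at each ordinary step, so there is room for $u_l$ and a further space. Thus exactly one choice of blocks gives an infinite sequence of rows.
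\end{proof}

We call a sequence $a=\pi(x)$ produced by Lemma \ref{machine} an \emph{output}. Finite lists of words are allowed, by taking the later words to be blanks. The \emph{interleaving} of three sequences $z^0,z^1,z^2$ is the sequence with $z_{3i+l}=z^l_i$.

\begin{lem}\label{pin}
Given finitely many outputs, there are a system and a window in which the solution set is a ball on which the hyperbolic unknowns are constant. For any three of the outputs $a^0,a^1,a^2$, some signal in the hyperbolic unknowns equals the interleaving of $[a^0],[a^1],[a^2]$ on this ball.
\end{lem}

\begin{proof}
Using Lemma \ref{digits}, add an output $a$ such that a shift $g$ of $[a]$ has $|g_0|<1/100$ and $|g_i|>1/6$ for $i\neq0$. By taking products of alphabets, we obtain all the outputs from one sequence $x$ as in Lemma \ref{machine}.

Encode $x$ by finitely many sequences of bits $b^l$. These are three copies of the indicator sequence of each letter, the shifts of these by one place, and the values at the gates of a Boolean circuit that tests membership in $\mathcal R$. The bits are then uniquely determined by finitely many initial values and finitely many rules. Each rule holds for all $i$ and involves at most three of the bits $b^l_i,b^l_{i+1},b^l_{2i}$.

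Assign to each $b^l$ a vector $e^l\in\{e_1,e_2,e_3\}$, giving different vectors to the three copies of an indicator. Introduce hyperbolic unknowns $Y^l$ and $Z^l$ with coefficients $100$ and $100^2-2$, and write $y^l_i=Y^l_{3i}$ and $\hat y^l_i=Z^l_{3i}$. Their intended values vanish off $3\Z$ and are given on $3\Z$ by
\[
y^l=[b^le^l],\qquad \hat y^l_i=y^l_{2i}.
\]
These values satisfy the recurrences. At these values, $g$ and each $[a]$ are integer combinations of shifts of the $y^l$, and we use the same names for these combinations of unknowns. Note that for any bit sequence $b$ and any basis vector $e$,
\begin{equation}\label{bit}
100\,[be]_i\in[\,b_i,\ b_i+1/49\,]\,e.
\end{equation}
We now add detectors that force the intended values, in four steps.

First, use Lemma \ref{robust} to require $|Y^l_n|,|Z^l_n|<10^{-5}$ for $n\notin3\Z$. The small lifts of these values satisfy the recurrence in $\R^3$ and are bounded, so they vanish. It follows that the interleaving of any three integer combinations of shifts of the $y^l$ and $\hat y^l$ is a signal.

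Second, require each $y^l_i$ to lie within $10^{-5}$ of one of the two segments given by \eqref{bit}. For the small lifts, the lattice vector $100y^l_i-y^l_{i+1}-y^l_{i-1}$ is within $1/10$ of $0$ or $e^l$, and so equals one of them. Thus $y^l=[\tilde b^le^l]$ for some bit sequence $\tilde b^l$.

Third, for each $l$ and each of the two sequences $\Delta_i=\hat y^l_i-y^l_i$ and $\Delta_i=\hat y^l_{i+1}-y^l_{i+2}$, add a detector whose signal interleaves $g$, $g+\Delta$ and $g-\Delta$. Take $E=\{0,1,2\}$, $\kappa<s_0/2$, and $w$ near the intended value of $-g_0$. Its equations say that $Q$ takes the same value at $w+g_0$ and at $w+g_0\pm\Delta_0$. By strict convexity on $B$, this forces $\Delta_0=0$. So $\hat y^l_i$ and $y^l_{2i}$ agree for $i=0,1$, and since they satisfy the same recurrence, they agree for all $i$. At the intended values we have $|\Delta_i|\leq1/98$, so $w+z_n\notin B$ for $n\notin E$. The detector is then satisfied exactly when $s=\kappa+Q(w+g_0)$.

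Fourth, consider a rule, and let $y^{(1)}_i,y^{(2)}_i,y^{(3)}_i$ be the terms, of the form $y^l_i$, $y^l_{i+1}$ or $\hat y^l_i$, that correspond to its bits. By \eqref{bit}, the sum $y^{(1)}_i+2y^{(2)}_i+4y^{(3)}_i$ lies in one of eight disjoint compact subsets of $\{|z|\leq1/6\}$, according to the values of the three bits. Use Lemma \ref{robust} to exclude the subsets that violate the rule.

Finally, confine the hyperbolic unknowns to a ball about their intended value that is small enough to fix the initial bits and to give a window. By uniqueness, $\tilde b^l=b^l$ for every solution. The remaining unknowns range over a product of balls, apart from the numbers $s$ of the third step, which are continuous functions of the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $K\subset[0,1]^d$ with $d\geq2$. An effectively closed set is the zero set of a computable function $F$. Brattka's computable version \cite{Brattka} of Kolmogorov's superposition theorem states that
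\[
F(x)=\sum_{q=0}^{2d}\psi\Big(\sum_{p=1}^d\psi_{pq}(x_p)\Big)
\]
for computable functions $\psi,\psi_{pq}$ of one variable. Introduce a new variable for each value of $\psi_{pq}$ and $\psi$ in this formula. Then $K$ is homeomorphic to a set of points $(x_1,\dots,x_M)$ defined by finitely many conditions $(L(x),L'(x))\in C$, where $L,L'$ are integer linear forms and $C\subset\R^2$ is compact and effectively closed.

Replace each $x_a$ by two vector variables in $\R^3$, meant to equal $(x_a,0,0)$ and $(0,x_a,0)$. This is enforced by requiring the first vector, the second vector and their sum to lie on segments of the first axis, the second axis and the diagonal between them. Thus $K$ is homeomorphic to the solution set of finitely many conditions
\[
\xi\in C,
\]
where $\xi$ is an integer combination of vector variables and $C$ is a compact effectively closed subset of the plane $\theta_3=0$. Confine the vector variables to a ball about $0$ on which every such $\xi$ has $|\xi|<1/100$. After scaling by a small rational number, the solution set lies in this ball and each $C$ lies in $\{|z|<1/100\}$.

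Represent each vector variable as $X_1-X_0$ for a periodic unknown $X$, keeping $X_0$ and $X_2$ very close to $0$. Now fix one condition $\xi\in C$, and let $X$ denote the corresponding combination of periodic unknowns, so that $\xi=X_1-X_0$. We impose the condition by a single detector. Its signal is $X$ plus the interleaving of $[a^0],[a^1],[a^2]$, for three outputs that we now choose.

The output $a^0$ serves to fix the unknowns of the detector. Choose $\kappa<s_0/2$, a positive $s_1<s_0/2$, and four points of $\{Q=s_1\}$ at which the gradients of $Q$ are affinely independent. By Lemma \ref{digits}, we can let $a^0$ consist of four quiet words such that the values $\zeta_1,\dots,\zeta_4$ of $[a^0]$ at their centers are as close to these points as we wish. By the implicit function theorem, the equations
\[
Q(w^*+\zeta_l)=s^*-\kappa\qquad(l=1,\dots,4)
\]
have a unique solution $(w^*,s^*)$ near $(0,s_1+\kappa)$. This solution is nondegenerate and the $\zeta_l$ are computable, so it is computable. Let $E$ consist of the four times $3i$ with $i$ one of the centers, and keep $(w+X_0,s)$ near $(w^*,s^*)$. The equations of the detector then say exactly that $(w+X_0,s)=(w^*,s^*)$.

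Let $a^2$ be the sequence of blanks. By Lemma \ref{digits}, the inequalities of the detector hold at all times not congruent to $1$ modulo $3$.

To choose $a^1$, consider
\[
\Omega=\{\zeta\in\T:Q(w^*+\zeta+c)>s^*\text{ for all }c\in C\}.
\]
This open set contains $\{|\zeta|>1/6\}$. Since $C$ is compact and effectively closed, an algorithm can list the closed rational boxes contained in $\Omega$. Each quiet word confines the value at its center to a computable box, whose size tends to zero with the length of the word. Let $a^1$ be the output that lists the quiet words whose boxes lie in $\Omega$. By Lemma \ref{digits}, the values of $[a^1]$ lie in $\Omega$ and are dense there. The remaining inequalities of the detector are therefore equivalent to
\begin{equation}\label{last}
Q(w^*+\zeta+\xi)\geq s^*\quad\text{for all }\zeta\in\Omega.
\end{equation}

If $\xi\in C$, then \eqref{last} holds by the definition of $\Omega$. Suppose that $\xi\notin C$. The body $\{Q\leq s^*\}$ is strictly convex and $C$ is planar, so some translate of the body contains $\xi$ and meets the plane of $C$ at most in $\xi$. After moving this translate slightly, it contains $\xi$ in its interior and still misses $C$. Hence \eqref{last} fails.

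Apply Lemma \ref{pin} to the outputs for all the conditions, and add the periodic unknowns and detectors just described. The product of the chosen balls is a window, provided that the hyperbolic unknowns are confined closely enough. The solution set in it is $K$ times a ball. Proposition \ref{realize} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{relative}]
List the rational open balls of $\R^d$ as $B_1,B_2,\dots$. Let $\mathcal K\subset[0,1]\times[0,1]^d$ be the set of pairs $(t,x)$ such that $t$ lies in the middle-thirds Cantor set and $x\notin B_i$ whenever the $i$th ternary digit of $t$ is $2$. This set is effectively closed, and every compact subset of $[0,1]^d$ is one of its slices.

Apply the construction to $\mathcal K$. One of the vector variables is $(\eta t,0,0)$ for a small constant $\eta>0$, and it is the value of $\varphi$ on the homology class of some $\gamma\in H$. Thus $\tr\rho(\gamma)$ is a constant plus or minus $2\cos(\eta t)$, which determines $t$.
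\end{proof}

\noindent\textit{Remark.} The groups above contain reflections and a doubly degenerate surface group, and we do not claim that they are finitely presented. Our argument does not treat torsion free groups or the dimensions $4\leq n\leq8$.

\section{Another Family of Deformation Spaces with Prescribed Topology}\label{projective}

For projective reflections, the numbers $\alpha_i(v_j)$ can be values of polynomials of any degree. This allows us to replace the Turing machine by a Diophantine equation and to prove the remaining part of our second theorem.

\medskip\noindent
\textbf{Theorem \ref{second}.} \textit{Every non-empty compact effectively closed set $K\subset\R^d$ is homeomorphic to an open subset of $AH(\Gamma,GL_N(\R))$, for some $N$ and some finitely generated $\Gamma$ with trivial radical.}
\medskip

Let $L=SL_3(\Z)^k$. A \emph{polynomial} on $L$ is a real polynomial in the entries of the components $h_i^{\pm1}$ of $h\in L$. Its degree is the least degree of such an expression, and it is \emph{symmetric} if it is unchanged by $h\mapsto h^{-1}$. Put
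\[
p_i=\tr h_i-3,\qquad q_i=\tr h_i^{-1}-3,\qquad n_i=p_i+q_i,\qquad \tau(x)=x(x+1)/2.
\]
On the integers, $\tau$ takes the values $0,1,3,6,\dots$. Call a polynomial \emph{solvable} if it is the sum of one of $p_i,q_i,n_i$ and an integer polynomial not involving $h_i$. A solvable polynomial takes every integer value on $L$.

\begin{lem}\label{zeros}
Let $F$ be solvable of degree $D$. A polynomial $f$ of degree at most $2D$ that vanishes at all zeros of $\tau(F)$ in $L$ is a constant multiple of $\tau(F)$.
\end{lem}

\begin{proof}
Let $\mathbf G=SL_3(\C)^k$ and $a\in\{0,-1\}$. The points of $\{F=a\}$ at which $h_i$ is conjugate to a companion matrix are parametrized by the other components, the conjugating matrix, and one free coefficient of the companion matrix. Integer parameters are Zariski dense and give points of $L$, so $f$ vanishes at all these points. Moreover, $dF\neq0$ there, and the omitted points have codimension at least $3$ in $\mathbf G$. Hence $\tau(F)$ divides $f$.

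It now suffices to show that degree is additive on products. Let $d(s)\in\mathbf G$ have all its components equal to ${\rm diag}(s,1,s^{-1})$. Let $\deg'f$ be the degree in $s$ of $f(x\,d(s)\,y)$ for generic $x,y\in\mathbf G$. This is additive, and $\deg'f\leq\deg f$. The space $\{\deg'\leq m\}$ is invariant under left and right translation, so it is spanned by the matrix coefficients of irreducible representations. Their highest weights $(a_i,b_i)_i$ satisfy $\sum(a_i+b_i)\leq m$. The representation of $SL_3$ with highest weight $(a,b)$ occurs in the tensor product of $a$ standard and $b$ dual representations, so these coefficients have degree at most $m$. Thus $\deg'=\deg$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Translate $K$ into $(1,\infty)^d$, and write $1/t$ for the coordinatewise inverse of $t$. For $p,q\in\Z^d$ and $a,b\in\Z$, put
\[
\theta=2+a+b\sqrt2,\qquad \ell(t)=\sum_{j=1}^d\big(\tau(p_j)t_j+\tau(q_j)/t_j\big)-\theta.
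\]
Call $(p,q,a,b)$ \emph{safe} if $\ell(t)>2$ and $\ell(1/t)>2$ for all $t\in K$. The safe tuples form a recursively enumerable set that is preserved by exchanging $p$ and $q$.

For each $t^*\in(1,\infty)^d-K$, some safe tuple satisfies
\begin{equation}\label{bad}
0<\ell(t^*)\,\ell(1/t^*)<4.
\end{equation}
To see this, let $M\to\infty$ and take $\tau(p_j)\sim M/t_j^*$ and $\tau(q_j)\sim Mt_j^*$. As long as $\ell(t^*)\in(0,1)$, the function $\ell/M$ converges locally uniformly to $\sum(t_j/t_j^*+t_j^*/t_j-2)$, which is positive away from $t^*$. So for large $M$ the tuple is safe and $\ell(1/t^*)>0$. Since $\Z[\sqrt2]$ is dense in $\R$, we can then choose $\theta$ to make $\ell(t^*)$ as small as required.

\smallskip\noindent\emph{The polynomials.}
By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, there is an integer polynomial $P(p,q,a,b,y)$ that has an integer zero $y$ exactly when the tuple is safe. Multiplying $P$ by its image under the exchange of $p$ and $q$, we may assume that it is invariant under this exchange.

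Read $p$ and $q$ from the first $d$ factors of $L$. Read $a$, $b$, the coordinates of $y$ and one more variable $z$ as the functions $n_i$ of further distinct factors. Choose $k$ so that two spare factors remain. Let $\nu=\sum_i(\|h_i-1\|^2+\|h_i^{-1}-1\|^2)$, where $\|\cdot\|^2$ is the sum of the squares of the entries, and put
\[
U=-\theta+(P^2+z^2)(4+a^2+2b^2)\,\nu.
\]
Splitting the sum that defines $\nu$, we can write $U=P_1+P_2+\sqrt2P_3$, where each $P_l$ is a symmetric integer polynomial that omits one of the spare factors. Fix $D\geq2$ larger than their degrees, and define
\[
u_t=\sum_{j=1}^d\big(t_j\,\tau(p_j+z^D)+t_j^{-1}\tau(q_j+z^D)\big)+U.
\]
Then $u_t(1)=-2$. If $P=z=0$ at $h$, then $u_t(h)=\ell(t)$ and $u_t(h^{-1})=\ell(1/t)$ for a safe tuple, and every safe tuple arises in this way. At every other $h\neq1$ we have $u_t(h)\geq U(h)\geq2$. In particular, $u_t(h)\geq2$ whenever $t\in K$ and $h\neq1$.

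If $P_l$ omits the spare factor $i$ and $X=n_i+z^D$, then
\[
P_l=\tau(X+P_l+1)-\tau(X+P_l)-\tau(X+1)+\tau(X).
\]
So $u_t$ is a signed sum of $2d+12$ terms $\lambda\tau(F)$, with each $F$ solvable of degree $D$. Twelve of the terms, six of each sign, have $F$ symmetric and $\lambda\in\{1,\sqrt2\}$.

Let $\Psi=(\Z/2)^4\times\Z/(2d+1)$, and let $\varepsilon:\Psi\to\{\pm1\}$ be a nontrivial character. Index the terms by distinct non-zero elements $e\in\Psi$ so that
\[
u_t=-\sum_e\varepsilon(e)\lambda_e\tau(F_e).
\]
We use elements of order two for the twelve symmetric terms, and opposite elements $e_j,-e_j$ for the terms with coefficients $t_j,t_j^{-1}$. Then $F_{-e}(h)=F_e(h^{-1})$, and $\lambda_e\lambda_{-e}\in\{1,2\}$ is independent of $t$.

\smallskip\noindent\emph{The representations.}
Let $H=L\times\Psi$. Let $V$ be the space of functions $c$ on $H$ such that each $c(\cdot,e)$ has degree at most $2D$ and $\sum_e\varepsilon(e)c(\cdot,e)=0$. Put $N=\dim V$. The space $V$ is invariant under left and right translation, and $H$ acts on it discretely and faithfully by left translation. Define $c_t\in V$ by
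\[
c_t(\cdot,0)=-u_t,\qquad c_t(\cdot,e)=-\lambda_e\tau(F_e),
\]
with $c_t(\cdot,e)=0$ for the unused non-zero elements $e$.

For $g\in H$, let $\alpha_g$ be evaluation at $g$ and let $v_g=g\cdot c_t$, so that $\alpha_{g'}(v_g)=c_t(g^{-1}g')$. We have $c_t(1)=2$. For $t\in K$ and $g\neq1$, the numbers $c_t(g)$ and $c_t(g^{-1})$ are both zero or both negative. Their product is $0$, $1$, $2$ or at least $4$, and which case occurs is independent of $t\in K$. The function $(1+\nu)^D$ is an interior point of the cone of positive functions in $V$, because a multiple of it dominates any given element of $V$. Lemma \ref{vinberg} therefore gives discrete faithful representations $\rho_t$, for $t\in K$, of a single group $\Gamma=W\rtimes H$ with trivial radical. This group is generated by $H$ and the reflection $r$ indexed by $1\in H$.

\smallskip\noindent\emph{The open set.}
The first cohomology of $SL_3(\Z)$ vanishes in every finite dimensional real representation \cite[Chapter IX]{Margulis}. By inflation and restriction, the same holds for $H$. So the representations of $H$ are semisimple and locally rigid \cite{Weil}, and $H$ has finitely many characters of dimension $N$. It follows that the conditions $\rho|_H\cong V$ and $\tr\rho(r)=N-2$ define an open subset of $AH(\Gamma,GL_N(\R))$.

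On this subset, $\rho(r)$ is a reflection, given by some pair $(\alpha,v)$. The function
\[
c(g)=\alpha(\rho(g)^{-1}v)=\tr\rho(g^{-1})-\tr\rho(rg^{-1})
\]
lies in $V$, since it is a combination of right translates of $v$. Expanding traces of words shows that $c$ determines the character of $\rho$.

The commutation relations of $W$ and Lemma \ref{zeros} give $c(\cdot,e)=-\lambda_e'\tau(F_e)$ for the used elements $e$, and $c(\cdot,e)=0$ for the unused non-zero ones. The constants $\lambda_e'$ depend continuously on the character. Let $\mathcal U$ be the open set on which they are all positive and $\lambda_{e_j}'>1$ for each $j$. On $\mathcal U$, the relations of orders $3$ and $4$ at points where $F_e=1$ give $\lambda_e'\lambda_{-e}'=\lambda_e\lambda_{-e}$. Hence $c=c_t$ with $t_j=\lambda_{e_j}'$.

If $t\notin K$, then \eqref{bad} gives $g=(h,0)$ with $0<c(g)c(g^{-1})<4$. The corresponding label is $\infty$, so $\rho$ cannot be discrete and faithful. Thus $t\in K$, and the map $t\mapsto\tr\rho_t$ is a continuous bijection from the compact set $K$ onto $\mathcal U$.
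\end{proof}

\end{document}
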